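# BAGGING, BEST SUBSET SELECTION AND THE OPTIMAL RATE OF PERSISTENCE

Claude

*Autonomous unpublished manuscript*

A bounded response is to be predicted from $m=n^\alpha$ explanatory variables, given $n$ observations. The benchmark is the best linear predictor that uses $k$ of the variables, and no model is assumed. Best subset selection, like every rule that selects $k$ variables, can miss this benchmark by an amount of order $\sqrt{k\log(m/k)/n}$. We show that Breiman's bagging reduces the amount to order $k\log(m/k)/n$, which no procedure can improve. Nothing is assumed about the explanatory variables.

This is a case of a general result for strongly convex losses. For any procedure that selects from a class of complexity $H$, the expected risk after bagging exceeds the expected training error by at most a constant times $H/n$. Two bootstrap samples suffice. When the procedure is empirical risk minimization, the optimal rate holds also in probability.

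A variant of the argument gives polynomial time procedures, with high probability guarantees, for linear regression with an arbitrary design and for prediction under an $l_1$ constraint with only second moments.

**1. Introduction and preliminaries.** We observe $Z^i=(Y^i,X^i)$, $i=1,\ldots,n$, independent with a common unknown distribution $F$, where $X^i\in\mathbb R^m$. The risk of a predictor $f$ is $L_F(f)=E_F\,l(Y,f(X))$. Its *excess risk* relative to a class is the amount by which $L_F(f)$ exceeds the smallest risk in that class. Greenshtein and Ritov [11] call a procedure *persistent* if its excess risk is below any fixed $\varepsilon>0$ with probability tending to one, uniformly in $F$, while $m$ and the class grow with $n$. We allow the procedure to return a predictor outside the class.

Let $A(k)$ be the set of vectors $\beta\in\mathbb R^m$ with at most $k$ nonzero entries. Greenshtein [10] showed, for general losses and $m=n^\alpha$, that empirical risk minimization over $A(k)$ is persistent when $k=o(n/\log n)$. That paper points to three further questions.

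- At what rate does the excess risk vanish?
- Why do some popular procedures overfit so little, although they search enormous classes?
- In regression, what can be achieved assuming only boundedness ([10], Remark 4)?

The first question has a disappointing answer for best subset selection itself. The set $A(k)$ is not convex, and two quite different subsets may have nearly the same risk. The excess risk is then of the order of the *square root* of $k\log(m/k)/n$. Breiman [6] proposed bagging as a remedy for such instability, and subset selection was one of his examples. Our main result is that this remedy is optimal: bagging removes the square root. The proof also bears on the other two questions.

We work with the following losses.

CONDITION 1. Predictions $u$ lie in $[-1,1]$. For every $y$, the function $l(y,\cdot)$ takes values in $[0,1]$ and is 1-Lipschitz, and $l(y,u)-\eta u^2$ is convex in $u$. Here $\eta\in(0,1]$ is fixed.

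After rescaling, the condition holds for the logistic loss and for the exponential loss of boosting. Our main example is the *regression setup*, where $|Y|\le1$, $l(y,u)=(y-u)^2/4$ and $\eta=1/4$. There $f_\beta(x)$ denotes $\sum\beta_jx_j$ clipped to $[-1,1]$, and
$$L_F(\beta)=\tfrac14E_F\Big(Y-\sum\beta_jX_j\Big)^2$$
is the risk without clipping. Clipping never increases the loss.

The *loss function* of a predictor $f$ is $h(z)=l(y,f(x))$. We write $Qh$ for the expectation of $h$ under a distribution $Q$, $\|h\|_Q$ for its $L_2(Q)$ norm, and $\|h\|=\|h\|_F$. If $f_1,\ldots,f_B$ have loss functions $h_1,\ldots,h_B$ and $w$ is a probability vector, then strong convexity and the Lipschitz property give

$$(1)\qquad L_F\Big(\sum_b w_bf_b\Big)\le\sum_b w_bFh_b-\frac\eta2\sum_{a,b}w_aw_b\|h_a-h_b\|^2 .$$

DEFINITION 1. Let $1\le s\le n$. A *resample* consists of $s$ draws with replacement from the data. A *base procedure* is any rule, possibly randomized, that maps a sample to a predictor. Apply it independently to $B$ independent resamples, obtaining $\hat f_1,\ldots,\hat f_B$. The *bagged predictor* is $\bar f=B^{-1}\sum_b\hat f_b$.

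Breiman's procedure is the case $s=n$. We write $\hat F$ for the empirical distribution of the data and $F^*$ for that of a resample.

*Earlier work.* The optimal rates of aggregation were identified by Tsybakov [22]; see also [19, 20]. It is known that rules which select a single predictor do not attain them [12]. They are attained by procedures built for the purpose: exponential weighting [12, 20], the star algorithm [2, 17], the two-step method of [15] and $Q$-aggregation [16]. The idea of paying for stochastic error with the negative term in (1) comes from this literature, in particular from [2, 15]. We use the offset complexity of Liang, Rakhlin and Sridharan [17]. Its concentration by the entropy method follows an idea of [13]. Persistence of the Lasso beyond the range treated in [11] is studied in [4].

Breiman [6] observed that the gain from bagging is a variance. Bühlmann and Yu [8] computed that gain for thresholding rules, where it changes a constant factor. Soloff, Barber and Willett [21] proved that bagging stabilizes any bounded procedure. The closest result in spirit is that of Larsen [14], who showed that bagging is optimal for classification when some member of the class makes no errors; see also [1]. There bagging saves a logarithmic factor. To our knowledge, it was not known that bagging attains the optimal rate of aggregation.

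Section 2 treats expected risk and arbitrary base procedures. Section 3 proves the optimal rate in probability. Section 4 concerns computationally feasible procedures, and Section 5 gives lower bounds. Our results do not cover the 0–1 loss, and they do not shorten the search over subsets.

**2. Bagging and overfit.** We first need a measure of the size of a class $\mathcal C$ of predictors. A *difference* is a function $d=h-h'$, where $h$ and $h'$ are loss functions of members of $\mathcal C$. Let $\mathcal D$ consist of the functions $\pm\lambda d$ and $\pm\lambda d^2$, with $d$ a difference and $0\le\lambda\le1$. For points $z_1,\ldots,z_N$ and independent symmetric signs $\tau_i$, put
$$W=\sup_{\phi\in\mathcal D}\sum_{i=1}^N\big(\tau_i\phi(z_i)-\phi(z_i)^2\big).$$
The *complexity* $H(\mathcal C)$ is the smallest $H\ge1$ such that $EW\le H$ for all $N\le n$ and all choices of the points. Lemma 2 below shows that it behaves like an entropy.

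CONVENTION. Throughout, $n\ge2$ and Condition 1 holds. The letters $C$ and $c$ denote positive absolute constants, which may change from line to line. Suprema and procedures are assumed measurable, and minimizers are assumed to exist.

THEOREM 1. *Let $\mathcal C_1\subset\mathcal C_2\subset\cdots$ be a finite or infinite sequence of classes, and let $H_k\ge\max\{k,H(\mathcal C_k)\}$. Suppose that the base procedure, applied to a resample, returns an index $\hat k$ and a predictor $\hat f\in\mathcal C_{\hat k}$. Then for every $F$ and every $B\ge2$,*

$$(2)\qquad E\,L_F(\bar f)\le E\Big[L_{F^*}(\hat f)+\frac{C\,H_{\hat k}}{\eta s}\Big].$$

*In particular, if the base procedure minimizes the empirical risk over a single class $\mathcal C$, then*
$$E\,L_F(\bar f)\le\inf_{f\in\mathcal C}L_F(f)+\frac{C\,H(\mathcal C)}{\eta s}.$$

In (2) the base procedure need not optimize anything. The reason behind the inequality is that a procedure can overfit by much more than $H/s$ only if it is unstable, and then bagging gains more than was lost.

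LEMMA 1. *Let $Q_N$ be the empirical distribution of $N\le n$ independent draws from any distribution $Q$, and let $H=H(\mathcal C)$. There is a random variable $r=r(Q,Q_N)\ge0$ with*

$$(3)\qquad E\exp(Nr^2/648)\le e^{H/2},$$

*such that every difference $d$ satisfies*

$$(4)\qquad |(Q-Q_N)d|\le r\|d\|_Q+r^2,$$

$$(5)\qquad \|d\|_{Q_N}\le2\|d\|_Q+r,\qquad \|d\|_Q\le2\|d\|_{Q_N}+r .$$

PROOF. Fix $z_1,\ldots,z_N$. Let $v$ attain the supremum $W$ in the closure of the set of vectors $(\phi(z_i))_{i\le N}$. The function $\lambda\mapsto\lambda\,\tau\cdot v-\lambda^2|v|^2$ is maximal on $[0,1]$ at $\lambda=1$. Hence $\tau\cdot v\ge2|v|^2$, and so $|v|^2\le W$.

Let $W^{(i)}$ be the value of $W$ after $\tau_i$ is replaced by an independent copy. Then
$$V_+:=\sum_iE\big[(W-W^{(i)})_+^2\mid\tau\big]\le2|v|^2\le2W.$$
Theorem 5 of [5] states that $V_+\le aW$ implies $\log Ee^{\lambda(W-EW)}\le a\lambda^2EW/(1-a\lambda)$ for $0<\lambda<1/a$. Taking $a=2$ and $\lambda=1/4$ gives $Ee^{W/4}\le e^{H/2}$.

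Now put
$$\xi=\sup_{\phi\in\mathcal D}\{(Q-Q_N)\phi-(Q+Q_N)\phi^2\}\ge0.$$
Replace $Q$ by the empirical distribution of an independent second sample, using Jensen's inequality, and exchange the $i$th points of the two samples at random. This gives $Ee^{N\xi/8}\le Ee^{(W+W')/8}$, where $W$ and $W'$ are formed from the two samples with opposite signs. By Cauchy–Schwarz the right side is at most $e^{H/2}$. Thus (3) holds for $r=9\sqrt\xi$.

Take $\phi=\pm d^2/3$ and use $d^4\le d^2$. We get $Q_Nd^2\le2Qd^2+4.5\xi$, and the same with $Q$ and $Q_N$ exchanged. This proves (5). Taking $\phi=\pm\lambda d$, $0<\lambda\le 1$, now gives
$$|(Q-Q_N)d|\le3\lambda Qd^2+5.5\,\xi/\lambda.$$
The choice $\lambda=\min\{1,\sqrt\xi/\|d\|_Q\}$ proves (4); the degenerate cases follow by taking limits. $\square$

We apply the lemma to $(F,\hat F)$ and, conditionally on the data, to $(\hat F,F^*)$. Combining (4) and (5), every difference satisfies

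$$(6)\qquad |(F-F^*)d|\le r\|d\|+r^2\quad\text{whenever } r\ge r(F,\hat F)+2r(\hat F,F^*).$$

Let $O$ be the set of indices that do not appear in the resample, and let $F_O$ be the empirical distribution of these *out-of-bag* observations. Each index belongs to $O$ with probability $q=(1-1/n)^s\ge1/4$. Given the resampled indices, the out-of-bag observations are independent draws from $F$ and are independent of the fitted predictor.

PROOF OF THEOREM 1. Let $h,h'$ be the loss functions fitted on the first two resamples, let $\hat k,\hat k'$ be the selected indices, and put $d=h-h'$. Let $F^*$ and $O$ refer to the first resample. Define the linear functional
$$U\phi=\frac1{qn}\sum_{i\in O}\big(F\phi-\phi(Z^i)\big).$$
Given the data and $h'$, both $(F-F^*)h'$ and $Uh'$ have expectation $(F-\hat F)h'$. Also $EUh=0$, since $h$ does not depend on the out-of-bag observations. Therefore

$$(7)\qquad E(F-F^*)h=E(F-F^*)d-E\,Ud .$$

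The left side is the expected overfit. The right side involves only the difference of two fits.

Apply Lemma 1 to each class $\mathcal C_k$, obtaining variables $r_k$, and put $\zeta=\sup_k(Nr_k^2/648-H_k)_+$. By (3), $Ee^\zeta\le1+\sum_ke^{-k/2}\le3$. The function $d$ is a difference for $\mathcal C_K$, where $K=\max\{\hat k,\hat k'\}$, and
$$Nr_K^2\le648(H_{\hat k}+H_{\hat k'}+\zeta).$$
Use this for the pairs $(F,\hat F)$, $(\hat F,F^*)$ and, when $O$ is not empty, $(F,F_O)$. For the last pair, (4) gives $|Ud|\le r'\|d\|+r'^2$ with $r'=4\sqrt{|O|/n}\;r_K(F,F_O)$. Together with (6), we obtain a variable $R$ with $ER^2\le C\,EH_{\hat k}/s$ and
$$|(F-F^*)d|+|Ud|\le2R\|d\|+2R^2\le\frac\eta4\|d\|^2+\frac{6R^2}\eta .$$
Thus (7) yields
$$E\,Fh\le E\,F^*h+\frac\eta4E\|d\|^2+\frac{C\,EH_{\hat k}}{\eta s}.$$
On the other hand, (1) with equal weights and $B\ge2$ yields
$$E\,L_F(\bar f)\le E\,Fh-\frac{\eta(B-1)}{2B}E\|d\|^2\le E\,Fh-\frac\eta4E\|d\|^2 .$$
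The last two displays prove (2). For empirical risk minimization, $EL_{F^*}(\hat f)\le EL_{F^*}(f)=L_F(f)$ for every $f\in\mathcal C$. $\square$

LEMMA 2. (a) *Let $0<\varepsilon\le1$. Suppose that, on any $n$ or fewer points, $\mathcal C$ has an $\varepsilon$-net in the supremum norm with at most $M$ members. Then*
$$H(\mathcal C)\le C\big(1+\log M+\log(1/\varepsilon)+n\varepsilon\big).$$

(b) *Let $\psi:\mathbb R\to[-1,1]$ be nondecreasing, and let $1\le k\le\min(m,n)$. The class of predictors $\psi(\sum\beta_jx_j)$, $\beta\in A(k)$, has complexity at most $Ck\log(e\max(m,n)/k)$.*

PROOF. (a) The net gives a $5\varepsilon$-net of $\mathcal D$ with at most $4M^2(1+1/\varepsilon)$ members. Passing to it changes $W$ by at most $15n\varepsilon$. For a fixed vector $v$ we have $E\exp\sum(\tau_iv_i-v_i^2)\le1$. Hence the expected maximum over the net is at most the logarithm of its size.

(b) Take $\varepsilon=k/n$ and fix a support of size $k$. For each point $x$ and each multiple $t$ of $\varepsilon$ in $[-1,1]$, the condition $\psi(\sum\beta_jx_j)\ge t$ is trivial or defines a halfspace of $\mathbb R^k$. There are at most $T=3n/\varepsilon$ such halfspaces, and they produce at most $(eT/k)^k$ membership patterns. Two vectors with the same pattern give predictions within $\varepsilon$ of each other. Thus $M\le(em/k)^k(3en^2/k^2)^k$, and (a) applies. $\square$

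COROLLARY 1. *Consider the regression setup with $m\ge n$, $s=n$ and $B\ge2$. The distribution of $X$ is arbitrary.*

(a) *Let $k\le n$. Let the base procedure compute the least squares fit on the best subset of size $k$, and clip it. Then*
$$E\,L_F(\bar f)\le\inf_{\beta\in A(k)}L_F(\beta)+C\,\frac{k\log(em/k)}n .$$

(b) *Suppose the base procedure also chooses $k$, by minimizing the empirical risk of the least squares fit plus $C_*k\log(em/k)/n$. If $C_*$ is a large enough absolute constant, then*
$$E\,L_F(\bar f)\le\min_{1\le k\le n}\Big\{\inf_{\beta\in A(k)}L_F(\beta)+C_*\frac{k\log(em/k)}n\Big\}.$$

PROOF. Apply (2) and Lemma 2(b). In (a), the training error after clipping is at most $L_{F^*}(\beta)$ for every $\beta\in A(k)$, and $EL_{F^*}(\beta)=L_F(\beta)$. In (b), the same reasoning applies to the whole bracket in (2). $\square$

REMARK 1. (a) Trees with $k$ leaves, axis-parallel splits and values in $[-1,1]$ have complexity $O(k\log(mn))$, by Lemma 2(a). Hence a random forest of such trees has expected risk within $O(k\log(mn)/n)$ above the expected training error of one tree, whatever the splitting rule.

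(b) Suppose $\mathcal C$ has uniform $L_2$ entropy of order $\varepsilon^{-p}$. The chaining bound of [17] makes $H(\mathcal C)/n$ of order at most $n^{-2/(2+p)}$ for $p<2$, and $n^{-1/p}$ for $p>2$. Under the entropy assumption alone, these rates for the excess risk cannot be improved [19]. So the optimality of bagging is not confined to parametric classes.

**3. Bagging and persistence.** Persistence is a statement about probabilities. The excess risk of $\bar f$ can be negative, so Markov's inequality does not turn Theorem 1 into such a statement. Indeed, when $B=2$ both fits may select the same inferior predictor with probability bounded away from zero. We now show that enough resamples remove this difficulty.

THEOREM 2. *Let the base procedure minimize the empirical risk over a class $\mathcal C$ of complexity $H$. Let $0<\delta\le1/2$ and $B\ge C\delta^{-Cs/n}\log(1/\delta)$. Then for every $F$, with probability at least $1-\delta$,*

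$$(8)\qquad L_F(\bar f)-\inf_{f\in\mathcal C}L_F(f)\le C\,\delta^{-Cs/n}\,\frac H{\eta s}.$$

For $s=n$, this is the rate $H/n$ at every fixed confidence level. For $s$ of order $n/\log(1/\delta)$, the bound is $CH\log(1/\delta)/(\eta n)$, and $B$ of order $\log(1/\delta)$ suffices.

The proof shows that a fit with large excess risk cannot have almost all the other fits close to it. If it did, it would be nearly independent of the data, so it could owe its success only to a fluctuation of ordinary size. A fraction of the resamples reverse such a fluctuation, as the next lemma shows.

LEMMA 3. *Let $|d|\le1$, let $\sigma^2$ be the variance of $d$ under $\hat F$, and let $J\ge1$ be an integer. Given the data, with probability at least $10^{-J}$,*
$$(F^*-\hat F)d\ge\sigma\sqrt{J/(2s)}-120J/s .$$

PROOF. Let $S$ be a sum of independent centered variables bounded by 2, with variance $w^2$. Then $P(S\ge w-120)\ge1/10$. For $w\ge40$ this follows from the Berry–Esseen theorem, whose error is at most $2/w$. For $w<40$ it follows from Chebyshev's inequality.

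If $J\le s$, split the draws into $J$ groups of size at least $s/(2J)$ and apply this bound in each group. If $J>s$, the right side in the lemma is below $-2$, so the inequality always holds. $\square$

We fix some notation for the rest of the section. Fix $f_0\in\mathcal C$, with loss function $h_0$. It suffices to prove (8) with $L_F(f_0)$ in place of the infimum, and then to pass to the limit along a minimizing sequence. Put
$$t=\log(1/\delta),\qquad u=1+st/n,\qquad r_0^2=C_0(H+u)/s,$$
where $C_0$ is a large absolute constant. Note that $C_0(H+t)/n\le r_0^2$. We may assume that $r_0$ is below a small absolute constant, since otherwise the right side of (8) exceeds 1. Write $P^*$ for probability given the data.

Call a resample, with fitted loss function $h'$, *irregular* if $|O|\ge n/8$ and at least one of the following fails:

$$(9)\qquad r(F,F_O)\le r_0,\qquad (F-F_O)(h'-h_0)\le C\big(\sqrt{t/n}\,\|h'-h_0\|+t/n\big).$$

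Apply (3) and Bernstein's inequality to the out-of-bag observations. With suitable constants, a resample is irregular with unconditional probability at most $\delta/400$.

Let $\mathcal E$ be the event that $r(F,\hat F)\le r_0$ and $P^*(\text{irregular})\le1/100$. By (3) and Markov's inequality, $P(\mathcal E)\ge1-\delta/2$.

LEMMA 4. *There is a nonrandom $\pi$, with $e^{-Cu}\le\pi\le1/30$, for which the following holds on $\mathcal E$. Fix any resample, with empirical distribution $F^*$ and fitted loss function $h$. Put $r=r_0+2r(\hat F,F^*)$. Let $h'$ be fitted on an independent resample, and let $\rho\ge0$ satisfy $P^*(\|h'-h\|>\rho)\le\pi$. Then*
$$F(h-h_0)\le Cr(\rho+r).$$

PROOF. Put $d=h-h_0$ and $\Delta=Fd$. We may assume $\Delta>0$. Let $\sigma^2$ be the variance of $d$ under $\hat F$.

We first bound $(F-\hat F)d$, using only that $\pi\le1/30$. Consider the independent resample. Since $E|O|\ge n/4$, we have $P^*(|O|\ge n/8)\ge1/7$. Given its size, $O$ is a uniformly chosen set. So by Chebyshev's inequality, the event that $|O|\ge n/8$ and $(F_O-\hat F)d>30\|d\|_{\hat F}/\sqrt n$ has probability below $1/100$.

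Since $1/7>2/100+1/30$, some resample satisfies (9) together with
$$\|h'-h\|\le\rho,\qquad (F_O-\hat F)d\le30\|d\|_{\hat F}/\sqrt n .$$
For this resample write
$$(F-\hat F)d=(F-F_O)(h-h')+(F-F_O)(h'-h_0)+(F_O-\hat F)d .$$
The first term is at most $r_0\rho+r_0^2$, by (4). For the second use (9), the bound $\|h'-h_0\|\le\rho+2\|d\|_{\hat F}+r_0$, and $\sqrt{t/n}\le r_0$. Finally, $\|d\|_{\hat F}\le\sigma+|\hat Fd|\le\sigma+\Delta+2r_0$. Altogether,

$$(10)\qquad (F-\hat F)d\le C_1\sigma\sqrt{t/n}+Cr_0(\rho+r_0+\Delta),$$

where $C_1$ is absolute. The coefficient of $\sigma$ does not involve $H$.

Now set $J=\lceil2C_1^2st/n\rceil\le Cu$ and $\pi=10^{-J}/3$. Consider another independent resample, with empirical distribution $F^{**}$ and fitted loss function $h''$.

- By Lemma 3, with probability at least $3\pi$ we have $(F^{**}-\hat F)d\ge C_1\sigma\sqrt{t/n}-Cr_0^2$.
- With probability at least $1-\pi$ we have $\|h''-h\|\le\rho$.
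- By (3), with probability at least $1-\pi$ we have $r(\hat F,F^{**})\le Cr_0$.

Choose a resample with all three properties. By the first property and (10),
$$(F-F^{**})d\le Cr_0(\rho+r_0+\Delta).$$
Since $h''$ is an empirical minimizer, $F^{**}h''\le F^{**}h_0$. Using (6),
$$F(h''-h_0)\le(F-F^{**})(h''-h)+(F-F^{**})d\le Cr_0(\rho+r_0+\Delta).$$
Likewise $F^*h\le F^*h''$, so (6) gives
$$F(h-h'')\le(F-F^*)(h-h'')\le r\rho+r^2 .$$
Adding the last two displays gives $\Delta\le Cr(\rho+r)+Cr_0\Delta$. As $r_0$ is small, the last term can be absorbed into the left side. $\square$

PROOF OF THEOREM 2. Condition on data in $\mathcal E$. For the $b$th resample, let $h_b$ and $r_b$ be as in Lemma 4. Let $\rho_b$ be an upper $\pi$-quantile of the distance from $h_b$ to an independent fit, so that
$$P^*(\|h'-h_b\|>\rho_b\mid h_b)\le\pi\le P^*(\|h'-h_b\|\ge\rho_b\mid h_b).$$
By Chernoff's bound, outside an event of probability at most $Be^{-\pi(B-1)/8}$, each $h_b$ is at distance at least $\rho_b$ from at least $\pi B/4$ of the other fits. By (3) and independence, outside an event of probability at most $e^{-B}$, we have $B^{-1}\sum_br_b^2\le Cr_0^2$. Since $1/\pi\le C\delta^{-Cs/n}$, the assumption on $B$ makes each of these probabilities at most $\delta/4$.

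On the remaining event, (1) and Lemma 4 give
$$L_F(\bar f)-L_F(f_0)\le\frac1B\sum_b\Big[Cr_b(\rho_b+r_b)-\frac{\eta\pi}8\rho_b^2\Big]\le\frac C{\eta\pi B}\sum_br_b^2\le\frac{Cr_0^2}{\eta\pi}.$$
Finally, $r_0^2/\pi\le Ce^{Cu}H/s\le C\delta^{-Cs/n}H/s$. $\square$

COROLLARY 2. *Let $m=n^\alpha$, $\alpha\ge1$, and $k\le n$. Let the base procedure minimize the empirical risk over the predictors $\psi(\sum\beta_jx_j)$, $\beta\in A(k)$, with $\psi$ as in Lemma 2. If $s=n$ and $B\to\infty$, however slowly, then the positive part of the excess risk of $\bar f$ is $O_p(k\log(em/k)/n)$, uniformly in $F$. In the regression setup, with $\psi$ the clipping function, the same holds relative to $\inf_{\beta\in A(k)}L_F(\beta)$.*

PROOF. Combine Theorem 2 with Lemma 2(b), and note that $L_F(f_\beta)\le L_F(\beta)$. $\square$

**4. Stacking and computationally feasible procedures.** Theorem 2 needs a minimizer over the clipped class. An ordinary least squares fit that is clipped afterward is not such a minimizer, and neither is a greedy fit. Clipped least squares can in fact fail with probability bounded away from zero [18]. We handle such procedures by choosing the weights of the average on held-out data, as in Breiman's stacking [7].

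Let $0<\delta\le1/2$ and $B=\lceil C\log(1/\delta)\rceil$, and suppose $n\ge2B$. Apply the base procedure independently to $B$ disjoint blocks of $s=\lfloor n/(2B)\rfloor$ observations. The *stacked predictor* $\tilde f$ is the convex combination of the $B$ fits with the smallest empirical risk on the remaining observations.

THEOREM 3. *Let the base procedure return predictors in a class of complexity $H$. Let $\phi(z)\ge0$ be a fixed function, possibly unbounded. Suppose that on every sample the training error of the base procedure is at most the sample mean of $\phi$. Then, with probability at least $1-\delta$,*
$$L_F(\tilde f)\le F\phi+C\,\frac{(H+\log n)\log(1/\delta)}{\eta n}.$$

We use Feige's inequality ([9], Theorem 1): if $S$ is a sum of independent nonnegative variables, each with mean at most 1, then $P(S<ES+1)\ge1/13$.

PROOF OF THEOREM 3. We may assume $F\phi\le1$. Let $F_b$ be the empirical distribution of block $b$ and $h_b$ its fitted loss function. By (3), we can choose $r^2=CH/s$ so that $P(r(F,F_b)>r)\le1/26$. For $a\ne b$, draw an arrow from $a$ to $b$ if
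$$r(F,F_b)\le r\qquad\text{and}\qquad(F_b-F)(\phi-h_a)\le2/s .$$

Condition on $h_a$, and apply Feige's inequality to the values of $(\phi-h_a+1)/2$ on block $b$. The arrows out of $a$ are independent, and each is present with probability at least $1/26$. Hence, outside an event of probability at most $B(25/26)^{B-1}\le\delta/2$, every block has an outgoing arrow. There is then a directed cycle.

If there is an arrow from $a$ to $b$, then $F_bh_b\le F_b\phi$ and (4) give
$$Fh_b-F\phi\le(F-F_b)(h_b-h_a)+(F_b-F)(\phi-h_a)\le r\|h_a-h_b\|+r^2+2/s .$$
Let $w$ be uniform on the cycle. Put $\bar h=\sum w_bh_b$ and
$$v=\sum_b w_b\|h_b-\bar h\|^2=\tfrac12\sum_{a,b}w_aw_b\|h_a-h_b\|^2.$$
The average of $\|h_a-h_b\|$ over the arrows of the cycle is at most $2\sqrt v$. By (1),
$$L_F\Big(\sum w_b\hat f_b\Big)-F\phi\le2r\sqrt v+r^2+\frac2s-\eta v\le\frac{CH}{\eta s}.$$

It remains to compare $\tilde f$ with the minimizer $f^\circ$ of $L_F$ over the convex hull of the fits. Condition on the fits, and let $d$ be the loss function of $\tilde f$ minus that of $f^\circ$. Applying (1) to their midpoint gives $Fd\ge\eta\|d\|^2/2$.

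By Lemma 2(a) with $\varepsilon=1/n$, the convex hull has complexity at most $CB\log n$. By Lemma 1 and the definition of $\tilde f$, with probability at least $1-\delta/2$ we have $Fd\le r'\|d\|+r'^2$, where $r'^2=CB\log(n)/n$. The two bounds on $Fd$ imply $Fd\le Cr'^2/\eta$, which completes the proof. $\square$

COROLLARY 3. *Consider the regression setup. Each of the following bounds holds with probability at least $1-\delta$, for a procedure that runs in polynomial time.*

(a) *If $m\le n$, then for every distribution of $X$,*
$$L_F(\tilde f)\le\inf_{\beta\in\mathbb R^m}L_F(\beta)+C\,\frac{m\log(en/m)\log(1/\delta)}n .$$

(b) *Let $m$ be arbitrary, suppose $EX_j^2\le1$ for all $j$, and put $\varepsilon_n=\log(mn)\log(1/\delta)/n$. Then for a given $R>0$,*
$$L_F(\tilde f)\le\inf_{\|\beta\|_1\le R}L_F(\beta)+C\big(R\sqrt{\varepsilon_n}+\varepsilon_n\big).$$

PROOF. Stacking is a convex quadratic program. For (a), use clipped least squares, take $\phi=(y-\sum\beta_jx_j)^2/4$, and apply Lemma 2(b) with $k=m$.

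For (b), use $k$ steps of the orthogonal greedy algorithm on the empirically normalized variables, and then clip. By Theorem 2.3 of [3], on a sample with empirical distribution $Q$, the mean squared residual of this algorithm exceeds that of any $\beta$ by at most $4(\sum|\beta_j|\,\|X_j\|_Q)^2/k$. By Cauchy–Schwarz, for $\|\beta\|_1\le R$ we may therefore take
$$\phi=\frac14\Big(y-\sum\beta_jx_j\Big)^2+\frac Rk\sum|\beta_j|x_j^2 .$$
Then $F\phi\le L_F(\beta)+R^2/k$ and $H\le Ck\log(mn)$. Choose $k=\lceil R/\sqrt{\varepsilon_n}\rceil$. In both parts, the infimum is reached by passing to the limit along a minimizing sequence. $\square$

The estimator of [18] improves on (a) statistically: $\log(1/\delta)$ enters additively, and $Y$ may be unbounded. It is not computationally efficient, however. The efficient procedures of [23] have bounds that involve the norms of $X$ and $\beta$. For $m=n^\alpha$, part (b) gives persistence with respect to $l_1$ balls of radius $o(\sqrt{n/\log n})$, with only second moments for the explanatory variables.

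REMARK 2. We return to Remark 4 of [10]. Under boundedness alone, no procedure that returns a linear predictor is persistent, even with respect to $A(1)$; compare [18]. To see this, let all variables other than $X_1$ vanish, and let $(Y,X_1)=(1,1/n)$ with probability one. A persistent procedure must then return $\hat\beta_1\ge n/2$ with probability tending to one. Now move mass $1/n$ to the point $(0,1)$. With probability at least $1/4$ the sample is unchanged, and such a $\hat\beta_1$ has risk at least $n/16$.

Once clipping is allowed, the whole range $k=o(n/\log n)$ is available. Corollaries 1 and 2 show that bagging attains the optimal rate throughout it.

**5. Lower bounds.** The following proposition is of a familiar type [12, 22]. We include it to show that the comparison between selection and bagging is sharp under our assumptions.

PROPOSITION 1. *Consider the regression setup with $|X_j|\le1$. Let $M=\lfloor m/k\rfloor\ge4$, and suppose $k\log M\le n$. Measure excess risk relative to $\inf_{\beta\in A(k)}L_F(\beta)$.*

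(a) *For every procedure there is an $F$ under which its expected excess risk is at least $ck\log(M)/n$.*

(b) *For every procedure that returns $f_{\hat\beta}$ with $\hat\beta\in A(k)$, there is an $F$ under which its expected excess risk is at least $c\sqrt{k\log(M)/n}$.*

PROOF. Arrange $kM$ of the variables in $k$ groups, $X_{j,i}$ with $j\le k$ and $i\le M$, and set the others to zero. Choose indices $i_1,\ldots,i_k$ independently and uniformly. Given them, an observation is generated as follows. The response $Y$ is a symmetric sign, and a group $j$ is chosen uniformly. Variables outside that group vanish. Inside it $X_{j,i}=Y\xi_i$, where the $\xi_i$ are independent signs with mean $\gamma$, except that $\xi_{i_j}$ has mean $\gamma+\varepsilon$.

Take $\gamma\in\{0,3/4\}$ and $\varepsilon=c\sqrt{k\log(M)/n}\le1/8$. Changing $i_j$ changes the law of the sample by a Kullback–Leibler divergence of at most $Cn\varepsilon^2/k\le(\log M)/4$. By Fano's inequality, every guess of $i_j$ is wrong with probability at least $1/4$.

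(a) Let $\gamma=0$. The regression function is $\varepsilon\sum_jX_{j,i_j}$, and the law of $X$ does not depend on the indices. Given that group $j$ is chosen, the $M$ candidates $\varepsilon X_{j,i}$ are at mutual $L_2$ distance $\sqrt2\,\varepsilon$. Guess $i_j$ by the candidate nearest to the fitted predictor. A wrong guess forces a conditional squared distance of at least $\varepsilon^2/2$ from the regression function. So the expected excess risk is at least $\varepsilon^2/32$.

(b) Let $\gamma=3/4$, and consider the mean squared error given that group $j$ is chosen. It is 1 if no variable of that group is selected. It is at least $1-\gamma^2=7/16$ if a single wrong variable is selected. The best value using only the right variable is $1-(\gamma+\varepsilon)^2$, and one member of $A(k)$ attains this in all groups.

There are at least as many groups with no selected variable as with two or more. So the average error over these two kinds of groups is at least $1/2>7/16$. Hence the groups in which the selected set is not $\{i_j\}$ lose, on average, at least $(\gamma+\varepsilon)^2-\gamma^2\ge\varepsilon$ each. Their expected proportion is at least $1/4$, so the expected excess risk is at least $\varepsilon/16$. $\square$

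Finally, when $s=n$, the power of $1/\delta$ in Theorem 2 cannot be replaced by a logarithm.

EXAMPLE 1. In the regression setup, let $Y=\pm1$ have mean $1/\sqrt n$. Let $\mathcal C$ consist of the two constants $\pm a/\sqrt n$, where $a\ge1$ is fixed. Let $p$ be the proportion of resamples that select the positive constant. A direct calculation shows that the excess risk of $\bar f$ equals
$$a(1-p)(1-ap)/n.$$
This is at least $a/(4n)$ when $p\le1/(2a)$.

Let $s=n$ and $n,B\to\infty$. By the central limit theorem, applied to the data and to the resamples, $p$ converges in distribution to $\Phi(G+1)$, where $G$ is standard normal with distribution function $\Phi$. Thus the probability that the excess risk is at least $a/(4n)$ is asymptotically at least
$$\Phi\big(\Phi^{-1}(1/(2a))-1\big)=a^{-1-o(1)},\qquad a\to\infty .$$
So the exponent of $1/\delta$ in (8) must be at least 1 when $s=n$. We have not determined its exact value.
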